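\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{The Kreuzer--Skarke bounds for Calabi--Yau complete intersections of arbitrary codimension}
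\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that every Calabi--Yau threefold defined by an irreducible nef-partition, of any length, satisfies $h^{1,1},h^{2,1}\leq 491$ and $|\chi|\leq 960$. These bounds are optimal. For hypersurfaces they were known from the computer classification of four-dimensional reflexive polytopes, which we do not use. The proof rests on a structure theorem: a Calabi--Yau threefold that is a complete intersection in a toric variety is, birationally, fibred in genus one curves, or fibred in K3 surfaces of degree at most $8$, or a finite quotient of a weighted complete intersection of one of fifteen types.
\end{abstract}

\section{Introduction}

This paper determines how large the Hodge numbers of the threefolds of toric mirror symmetry can be. We begin with the background.

Batyrev \cite{Ba} attached a family of Calabi--Yau hypersurfaces to each reflexive polytope. Kreuzer and Skarke \cite{KS} listed the $473\,800\,776$ reflexive polytopes of dimension four by computer. All the resulting threefolds satisfy
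\begin{equation}\label{KS}
h^{1,1}\leq 491,\qquad h^{2,1}\leq 491,\qquad |\chi|\leq 960. \tag{*}
\end{equation}
Equality occurs for the resolved hypersurface of degree $84$ in $\PP(1,1,12,28,42)$, which has $(h^{1,1},h^{2,1})=(11,491)$, and for its mirror.

Borisov \cite{Bo} extended the construction to complete intersections. A nef-partition $\Delta=\Delta_1+\cdots+\Delta_r$ of a reflexive polytope of dimension $r+3$ defines a threefold of codimension $r$. Its Hodge numbers are encoded by the stringy $E$-function of the Cayley polytope $\Delta_1*\cdots*\Delta_r$, which is a Gorenstein polytope \cite{BB2,BN}. Nill and Schepers \cite{NS} showed that the stringy $E$-function of any Gorenstein polytope is a polynomial, and Knupfer and Nill \cite{KN} determined its degree.

Since $r$ is unbounded, no enumeration of polytopes can bound the coefficients. Batyrev and Nill asked whether they are bounded up to a common factor \cite[Question 4.21]{BN}. For nef-partitions, Borisov and Li \cite{BL} proved boundedness by a non-effective method, and asked for a more combinatorial proof. A recent preprint of Xu \cite{Xu} shows that a uniform bound exists for all Calabi--Yau threefolds. Special classes of toric complete intersections have been enumerated, for instance in \cite{KKRS,Gh}. To our knowledge the optimal bound was not known for any $r\geq 2$. We show that it is the same as for hypersurfaces.

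\begin{theorem}\label{main}
Let $\Delta=\Delta_1+\cdots+\Delta_r$ be an irreducible nef-partition of a reflexive polytope of dimension $r+3$, where $r\geq 1$ is arbitrary. Then the associated Calabi--Yau threefold satisfies \eqref{KS}.
\end{theorem}

By mirror duality this follows from a one-sided bound. That bound needs no reflexivity, nefness or genericity.

\begin{theorem}\label{general}
Let $P$ be a complete toric variety of dimension $r+3$, and let $s_1,\ldots,s_r$ be nonzero sections of Weil divisors whose sum is anticanonical. Let $X$ be a Calabi--Yau threefold birational to a generically reduced component of $\{s_1=\cdots=s_r=0\}$ that meets the open torus. Then
\[ h^{2,1}(X)\leq 491\qquad\text{and}\qquad \chi(X)\geq -960. \]
If $X$ has no rational fibration in genus one curves or K3 surfaces, then $h^{2,1}(X)\leq 149$.
\end{theorem}

The last bound is attained by the double octic. It may be compared with the computer result of Huang and Taylor \cite{HT} that toric hypersurfaces with $h^{2,1}\geq 150$ are genus one fibred.

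The main step is the structure theorem, Theorem~\ref{structure}. We present $X$ with as few equations as possible, and study a smallest lattice simplex around the origin whose vertices are admissible as rays of the ambient fan. Minimality forces an elementary step function to be almost monotone, and this leaves a short list of weights. Two of the tools have precedents: determinantal contraction appears in \cite{CDLS}, and simplices around the origin underlie the classification \cite{KS}.

Section~\ref{prelim} fixes the definitions, and Section~\ref{sec:structure} proves the structure theorem. In Section~\ref{sec:count} we count moduli in each of its three cases. For genus one fibrations we adapt the Weierstrass count of Taylor \cite{Ta}, which builds on work of Grassi and Gross \cite{Gra,Gro}; see \cite{KVX} for physical bounds on $h^{1,1}$ in that case. For K3 fibrations we restrict the Borcherds form to the base curve, an idea taken from \cite{BKPS}. Section~\ref{sec:nef} deduces Theorem~\ref{main}, and Section~\ref{sec:questions} lists what remains open.

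\section{Definitions and preliminaries}\label{prelim}

\subsection{Calabi--Yau threefolds}

A \emph{Calabi--Yau threefold} is a smooth complex projective threefold $X$ with $K_X\cong\cO_X$ and $H^1(X,\cO_X)=0$. It is not uniruled, and $\chi(X)=2(h^{1,1}-h^{2,1})$. We use the following standard facts.
\begin{itemize}
\item[(F1)] The deformation space $\Def(X)$ is smooth of dimension $h^{2,1}$, and $t\mapsto H^{3,0}(X_t)$ is an immersion into $\PP(H^3(X,\C))$. All line bundles on $X$ extend to small deformations.
\item[(F2)] Every minimal model of $X$ is a Calabi--Yau threefold with the same Hodge numbers \cite{Ko1}.
\item[(F3)] A connected linear algebraic group acts trivially on a variety that is not uniruled. A normal projective variety with $K\sim 0$ that is not uniruled has canonical singularities, by \cite{BDPP}.
\end{itemize}

\begin{lemma}\label{periods}
Suppose that every small deformation $X_t$ of $X$ has a dominant rational map to a smooth projective threefold $Z_t$ with $p_g=1$, defined over a field of transcendence degree at most $c$ over $\Q$. Then $h^{2,1}(X)\leq c$.
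\end{lemma}

\begin{proof}
The $Z_t$ are fibres of countably many smooth projective families with bases of dimension at most $c$. Pullback of rational cohomology maps $H^{3,0}(Z_t)$ onto $H^{3,0}(X_t)$, and there are only countably many rational linear maps. So the points $H^{3,0}(X_t)$ lie in countably many holomorphic images of manifolds of dimension at most $c$. Now apply (F1).
\end{proof}

\begin{definition}
We call $X$ \emph{genus one fibred} if it has a dominant rational map to a surface whose general fibre has geometric genus one. We call $X$ \emph{K3 fibred of degree at most $8$} if it has a dominant rational map to a curve whose generic fibre is birational to a K3 surface $S$ that carries a divisor $H$ with $0<H^2\leq 8$. Here $S$ and $H$ are defined over the function field of the curve.
\end{definition}

\begin{lemma}\label{fibrations}
\begin{itemize}
\item[(1)] If $X$ is genus one fibred, then some minimal model of $X$, and each small deformation of that model, has a morphism with connected fibres onto a normal surface, with general fibre of genus one.
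\item[(2)] Suppose that $X$ has a rational fibration over a curve with generic fibre birational to a K3 surface $S$. Then the fibration is a morphism to $\PP^1$ on some minimal model. If the geometric Picard lattice of $S$ contains a nonzero Galois invariant isotropic class, then $X$ is genus one fibred.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Resolve the map. The exceptional divisors have positive discrepancy and the canonical class has degree zero on a general fibre, so they miss that fibre. Hence an ample divisor on the surface pulls back to a movable divisor of Iitaka dimension two on $X$. By log abundance \cite{KMM}, it is semiample after flops. The statement on deformations is \cite[Thm.~1]{Ko2}.

(2) The base is rational because $H^1(X,\cO_X)=0$. The canonical class of a relative minimal model is a pullback from the base. It has degree zero since $\kappa(X)=0$, so this is a minimal model of $X$. Given an invariant isotropic class, we may assume that it lies in the closure of the positive cone. The unique nef class in its Weyl group orbit is again invariant. A multiple of it defines a genus one fibration on $S$ over the function field.
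\end{proof}

\subsection{Toric presentations and circuits}

Let $M$ and $N$ be dual lattices of rank $r+3$, and let $\TT=\Spec\C[M]$. For nonzero Laurent polynomials $f_1,\ldots,f_r\in\C[M]$ and $u\in N_\R$, put
\[ \nu_j(u)=-\min\{\langle m,u\rangle \mid m\in\operatorname{supp}f_j\},\qquad \nu(u)=\nu_1(u)+\cdots+\nu_r(u). \]
These functions are convex, positively homogeneous and integral on $N$. A \emph{ray} is a nonzero $u\in N$ with $\nu(u)\leq 1$. It need not be primitive.

\begin{definition}
The $f_j$ form a \emph{toric presentation} of $X$ if
\begin{itemize}
\item[(1)] $X$ is birational to an irreducible component $Z$ of the scheme $V(f_1,\ldots,f_r)\subset\TT$, and this scheme is reduced at the generic point of $Z$;
\item[(2)] the rays positively span $N_\R$.
\end{itemize}
The presentation is \emph{minimal} if $r$ is as small as possible for $X$.
\end{definition}

The threefolds in Theorem~\ref{general} have toric presentations. Indeed, choose invariant representatives of the $r$ divisors that add up to the toric boundary. The sections become Laurent polynomials, and the primitive generators of the fan of $P$ satisfy $\nu\leq 1$.

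A \emph{circuit} is a set $A$ of rays that has, up to scaling, a unique linear relation
\[ \sum_{a\in A}w_a\,a=0, \]
in which all $w_a>0$. We take the \emph{weights} $w_a$ to be coprime integers. By (2) and Carath\'eodory's theorem, every ray belongs to a circuit. A circuit of the form $\{a,-a\}$ is called a \emph{pair}.

Given a circuit $A$, let $V$ be its linear span and $\TT_V\subset\TT$ the corresponding subtorus. Choose a splitting $\TT=\TT_V\times\TT'$. The torus of $\PP(w)=\Proj\C[x_a\mid a\in A]$ maps onto $\TT_V$, with kernel $G\cong(V\cap N)/\Z A$.

Choose integers $d_{ja}\geq\nu_j(a)$ with $\sum_jd_{ja}=1$ for each $a\in A$. In $f_j$, replace the $\TT_V$-part of each monomial $\chi^m$ by $\prod_ax_a^{\langle m,a\rangle+d_{ja}}$. This gives a form $g_j\in\C[\TT'][x_a\mid a\in A]$ of weighted degree $d_j=\sum_aw_ad_{ja}\geq 0$. If $d_j=0$, then $f_j$ is a monomial times a function on $\TT'$. We put
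\[ I=\{j\mid d_j>0\},\qquad \delta=|A|-1-|I|. \]
Then $\sum_{j\in I}d_j=\sum_aw_a$, and $\delta$ is the expected dimension of $V(g_j\mid j\in I)\subset\PP(w)$.

\section{The structure of toric complete intersections}\label{sec:structure}

Throughout this section $X$ is a Calabi--Yau threefold with a toric presentation.

\subsection{The fibration attached to a circuit}

The equations are not assumed to be general. The following lemma takes the place of Bertini's theorem.

\begin{lemma}\label{adjunction}
Let $g_1,\ldots,g_e$ be forms of positive degrees $d_j$ on $\PP(w)$, over an algebraically closed field $k$ of characteristic zero, with $\sum d_j=\sum w_a$. Let $Y$ be a generically reduced component of $V(g_1,\ldots,g_e)$ that has positive dimension, meets the torus, and is not uniruled.

Then $R=k[x]/(g_1,\ldots,g_e)$ is a normal domain, and it is a complete intersection of codimension $e$. The variety $Y=\Proj R$ has trivial canonical class and canonical singularities. The multiplicative group acts freely on $\Spec R$ in codimension one.
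\end{lemma}

\begin{proof}
Let $\widehat Y$ be the affine cone over $Y$, and let $c$ be its codimension. Choose a set $J$ of $c$ indices such that the $dg_j$, $j\in J$, are independent at the generic point of $\widehat Y$. The residue $\eta$ of $dx/\prod_{j\in J}g_j$ is a rational top form on $\widehat Y$. It is homogeneous of degree $b=\sum_{j\notin J}d_j\geq 0$.

Let $E$ be a prime divisor on the normalisation of $\widehat Y$. We claim that $\ord_E\eta\leq 0$, with equality only if $V(g_j\mid j\in J)$ is smooth at the generic point of the image of $E$.

Take $c$ general linear combinations of generators of the ideal of $\widehat Y$. They define a reduced complete intersection $Y'$, and their ideal of maximal Jacobian minors has the least possible order along $E$. So their residue $\eta'$ satisfies $\ord_E\eta\leq\ord_E\eta'$. Since $\eta'$ generates the dualising sheaf of $Y'$, the number $-\ord_E\eta'$ is the order of the conductor. It is nonnegative, and vanishes only if $Y'$ is normal, hence smooth, at the point in question. If $\ord_E\eta=0$, both Jacobian ideals therefore have order zero. This proves the claim.

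On the normalisation of $Y$ we obtain $K+D\sim_\Q\cO(-b)$. Here $D$ is effective, and its support consists of the poles of $\eta$ and the divisors with nontrivial stabiliser. If $b>0$ or $D\neq 0$, then $K$ is negative on general complete intersection curves, and $Y$ is uniruled \cite{MM}. Hence $b=0$ and $D=0$. So $c=e$, and $\Spec R$ is smooth at every point of codimension one of $\widehat Y$.

By Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA}, $\Spec R$ is connected in dimension $\dim\widehat Y-1$. If it had other components, one of them would meet $\widehat Y$ in a divisor, which is impossible. So $R$ is a complete intersection, regular in codimension one, and hence normal. Finally, $Y$ is canonical by (F3).
\end{proof}

Let $A$ be a circuit, let $Z'$ be the closure of the image of $Z$ in $\TT'$, and put $K=\C(Z')$. The generic fibre $Z_K$ is a generically reduced component of the subscheme of $\TT_{V,K}$ defined by the $f_j$ with $j\in I$. Its geometric components are not uniruled, and neither are their preimages in $\PP(w)$. They have dimension at least $\delta$, so Lemma~\ref{adjunction} gives the following.

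\begin{proposition}\label{fibre}
If $\delta\leq 0$, then $Z_K$ has dimension zero. If $\delta\geq 1$, then $Z_{\overline K}$ is birational to $Y/G$, where $Y=V(g_j\mid j\in I)\subset\PP(w)$ has dimension $\delta$ and satisfies the conclusions of Lemma~\ref{adjunction}. In particular $\delta\leq 3$, and $X$ is genus one fibred if $\delta=1$. \qed
\end{proposition}

\subsection{Removing equations}

\begin{lemma}\label{eliminate}
Let $A$ be a circuit with $k+1$ elements, all of weight $1$, and with $G$ trivial. Suppose that $\delta=-1$, or that $\delta=0$ and $k\geq 2$. Then the presentation is not minimal.
\end{lemma}

\begin{proof}
Multiply the $f_j$ by monomials with product $1$, so that $f_j\in\C[\TT']$ and $d_{ja}=0$ for $j\notin I$. This does not change $\nu$. Put $\nu_I=\sum_{j\in I}\nu_j$, and write $\bar u$ for the image of $u$ in $N/(V\cap N)$. By Proposition~\ref{fibre}, $Z_K$ is an isolated reduced point of $V(g_j\mid j\in I)\subset\PP^k_K$.

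If $\delta=-1$, the $g_j$ with $j\in I$ are $k+1$ linear forms, of rank $k$ over $K$. Let $D\in\C[\TT']$ be their determinant. Near the generic point of $Z'$, Cramer's rule identifies their zero scheme in $\PP^k\times\TT'$ with $V(D)$. So $X$ is birational to a generically reduced component of $V(D,f_j\mid j\notin I)$.

Each term of $D$ uses each variable $x_a$ once. Since $\sum_{j\in I}d_{ja}=1$, its exponent is a sum $\sum_{j\in I}m_j\in V^\perp$ with $m_j\in\operatorname{supp}f_j$. The new function $\nu'$ therefore satisfies $\nu'(\bar u)\leq\nu(u)$, and the new rays span positively. We have a presentation with $r-k$ equations.

If $\delta=0$, we have $k-1$ linear forms and one quadric. Over $K$, the linear forms cut out a line, on which the quadric has two distinct zeros. Let $D\in\C[\TT']$ be the discriminant of the quadric on this line. It is a bordered determinant, of degree two in the coefficients of each $g_j$ and of weight two in each $x_a$. So its support lies in $V^\perp$ and in twice the Newton polytope of $\prod_{j\in I}f_j$.

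Near the generic point of $Z'$, the zero scheme of the $g_j$ is the double cover $z^2=D$. We present $X$ in $\TT'\times\C^*$ by $z-D/z$ and the $f_j$ with $j\notin I$. Then
\[ \nu'(\bar u,n)\leq\max\bigl(-n,\;n+2\nu_I(u)\bigr)+\sum_{j\notin I}\nu_j(u). \]
Hence $\nu'(\bar u,-\nu_I(u))\leq\nu(u)$ and $\nu'(0,\pm1)=1$, so the new rays span positively. There are $r-k+1<r$ equations.
\end{proof}

From now on the presentation is minimal. The \emph{width} of $f_j$ along $a$ is $\nu_j(a)+\nu_j(-a)\geq 0$.

\begin{lemma}\label{pairs}
Along a pair, one $f_j$ has width two and all the others have width zero. If every circuit is a pair, then $X$ is genus one fibred.
\end{lemma}

\begin{proof}
The widths along a pair $\{a,-a\}$ add up to at most two. Suppose that none equals two. They do not all vanish, because $Z$ is not ruled. So some width is one, and $a$ is primitive. Also $r\geq 2$, since otherwise $Z$ would be rational or ruled. We can then choose the $d_{j,\pm a}$ so that two of the degrees $d_j$ equal $1$. This contradicts Lemma~\ref{eliminate}.

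If every circuit is a pair, there are $r+3$ linearly independent pairs. Two of them have the same equation of width two, and no other equation varies along the two-dimensional torus that they generate. The generic fibre of the projection of $Z$ along this torus is a union of curves whose Newton polygons have width at most two in two independent directions. Such a polygon has at most one interior lattice point. So the curves have genus at most one, and they are not rational.
\end{proof}

\subsection{Circuits of minimal volume}

Let $\vol(A)$ be the normalised volume of the simplex $\operatorname{conv}(A)$ with respect to $V\cap N$. Assume that some circuit is not a pair. \emph{Fix such a circuit $A$ with $\vol(A)$ as small as possible.}

Let $\Theta$ be the set of $\theta\in[0,1)^A$ for which $u_\theta=\sum_a\theta_aa$ lies in $N$. Modulo $\Z^A$ it is a compact group of dimension one, with component group $G$. Its identity component consists of the vectors of fractional parts $\{tw\}$. We define
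\[ c(\theta)=\sum_{j=1}^r\Bigl\lfloor\sum_a\theta_ad_{ja}\Bigr\rfloor . \]
By convexity and integrality, $\nu(u_\theta)\leq c(\theta)$. For $j\notin I$ the inner sum is an integer. Writing $\bar\theta=\{-\theta\}$, we get
\begin{equation}\label{symmetry}
c(\theta)+c(\bar\theta)=\#\{a\mid\theta_a\neq0\}-\#\Bigl\{j\in I\Bigm|\sum_a\theta_ad_{ja}\notin\Z\Bigr\}.
\end{equation}
For general $\theta$ in any component of $\Theta$, the right-hand side is $\delta+1$.

\begin{lemma}\label{minimal}
If $\theta\in\Theta$ and $u_\theta\notin\{0\}\cup(-A)$, then $c(\theta)\geq 2$. In particular, $G$ is trivial if $\delta\leq 2$.
\end{lemma}

\begin{proof}
Suppose that $u=u_\theta$ is nonzero and $c(\theta)\leq 1$. Then $u$ is a ray. Let $\omega_a$ be the index of $\Z(A\setminus\{a\})$ in $V\cap N$. Then $\sum\omega_aa=0$ and $\vol(A)=\sum\omega_a$.

Choose $b\in A$ for which $s=\theta_b/\omega_b$ is maximal. The relation
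\[ u+\sum_{a\neq b}(s\omega_a-\theta_a)\,a=0 \]
has nonnegative coefficients, and its support is a circuit $A'$ containing $u$. Multiplying the coefficients by $\omega_b$ gives the maximal minors of $\{u\}\cup A\setminus\{b\}$. So the simplex with these vertices has volume
\[ \theta_b\vol(A)+\omega_b\Bigl(1-\sum_a\theta_a\Bigr)\leq\theta_b\vol(A)+(1-\theta_b)\omega_b<\vol(A). \]
Since $\operatorname{conv}(A')$ is a face of that simplex, $\vol(A')<\vol(A)$. So $A'$ is a pair, and $u\in-A$.

If $\theta$ is outside the identity component, then $u_\theta$ and $u_{\bar\theta}$ do not lie in $\Z A$. Hence \eqref{symmetry} gives $\delta+1\geq 4$.
\end{proof}

On the identity component we write, for $0\leq t<1$,
\[ n(t)=\sum_a\fl{tw_a},\qquad c(t)=c(\{tw\})=\sum_{j\in I}\fl{td_j}-n(t). \]
This is the step function familiar from hypergeometric series. It is right continuous, and its left limits satisfy $c(t^-)+c(1-t)=\delta+1$. At a reduced fraction with denominator $q$ it jumps by
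\[ \varepsilon(q)=\#\{j\in I\mid q\text{ divides }d_j\}-\#\{a\mid q\text{ divides }w_a\}. \]
Hence, with $\varphi$ denoting Euler's function,
\begin{equation}\label{total}
\sum_{q\geq2}\varepsilon(q)\varphi(q)=\delta+1 .
\end{equation}
The numbers $\varepsilon(q)$ determine the weights and the degrees, up to cancelling a weight against an equal degree. We call the cancelled data the \emph{type} of $A$, and write $X_{d_1,d_2,\ldots}(w)$ for it.

\begin{lemma}\label{steps}
\begin{itemize}
\item[(1)] If $n(t)\geq 2$, then $c(t)\geq 2$.
\item[(2)] Suppose that $n(t)=1$, and let $z\in A$ be the element with $\fl{tw_z}=1$. Then $c(t)\geq 1$. If $c(t)=1$, then after renumbering $d_1\geq 2w_z$, $\fl{td_1}=2$, and $\fl{td_j}=0$ for $j\neq1$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $u_{\{tw\}}=-\sum\fl{tw_a}a$ with $0\leq\fl{tw_a}<w_a$. This vector lies in $\{0\}\cup(-A)$ only if $n(t)\leq 1$. So (1) follows from Lemma~\ref{minimal}.

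In (2), suppose that $c(t)\leq 1$. Then $-z$ is a ray. By Lemma~\ref{pairs}, some $g_j$, say $g_1$, has a monomial divisible by $x_z^2$. Thus $d_1\geq 2w_z$ and $\fl{td_1}\geq2$, whereas $\sum\fl{td_j}=c(t)+1\leq 2$.
\end{proof}

\begin{proposition}\label{types}
We have $\delta\in\{1,2,3\}$. If $\delta=2$, the type of $A$ is one of
\[ X_{2,2,2}(1^6),\quad X_{2,3}(1^5),\quad X_4(1^4),\quad X_5(1^3,2),\quad X_6(1^3,3). \]
If $\delta=3$, it is one of the fifteen types in Table~\ref{table}.
\end{proposition}

\begin{table}[ht]
\[
\begin{array}{lr|lr|lr}
\text{type}&\mu&\text{type}&\mu&\text{type}&\mu\\ \hline
X_5(1^5)&101&X_{2,2,2,2}(1^8)&65&X_{3,4}(1^5,2)&79\\
X_6(1^4,2)&103&X_{2,2,3}(1^7)&73&X_{4,4}(1^4,2^2)&73\\
X_8(1^4,4)&149&X_{2,4}(1^6)&89&X_{4,6}(1^3,2^2,3)&79\\
X_{10}(1^3,2,5)&145&X_{2,6}(1^5,3)&129&X_{6,6}(1^2,2^2,3^2)&61\\
X_7(1^4,3)&122&X_{3,3}(1^6)&73&X_8(1^3,2,3)&106
\end{array}
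\]
\caption{The types with $\delta=3$. The number $\mu$ is defined in \eqref{mu}.}\label{table}
\end{table}

\begin{proof}
By Lemma~\ref{steps}, $c\geq 0$, so $\delta\geq-1$. Suppose that $\delta\leq0$. For $t$ close to $1$ we have $c(t)=\delta+1\leq 1$, so $n(t)=\sum(w_a-1)\leq 1$. If this sum were $1$, Lemma~\ref{steps}(2) would give both $d_1\geq4$ and $d_1-1=2$. So all weights are $1$. Also $G$ is trivial, and $|A|\geq 3$ because $A$ is not a pair. This contradicts Lemma~\ref{eliminate}. Hence $1\leq\delta\leq3$.

Suppose first that $\varepsilon(q)\geq0$ for all $q\geq 2$. For $\delta=2$, equation \eqref{total} has four solutions, which are the listed types other than $X_5$. For $\delta=3$ it has fourteen, the classical hypergeometric cases of \cite{DM}. Thirteen of them are in the table, and the last has $\varepsilon(12)=1$. In that case $c(1/3)=1$. But a degree is divisible by $12$ and $\varepsilon(6)=0$, so a weight is divisible by $6$. Then $n(1/3)\geq2$, contrary to Lemma~\ref{steps}(1).

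Now suppose that $\varepsilon(q)<0$ for some $q\geq 2$. Then a weight is divisible by $q$. For $0<p<q$ coprime to $q$, we have $n(p/q)\geq p$ and $c((p/q)^-)>c(p/q)\geq1$.

If $q=2$, then $c((1/2)^-)+c(1/2)\leq4$ forces $c(1/2)=1$. By Lemma~\ref{steps}, one weight is $2$, one degree is $4$ or $5$, and all other weights and degrees are $1$. As $\varepsilon(2)<0$, that degree is $5$. This is $X_5(1^3,2)$, with $\delta=2$.

Let $q\geq3$, and let $p\leq q-2$ be coprime to $q$. Then $n(1-p/q)\geq 2$, so
\[ 1\leq c(p/q)<c((p/q)^-)=\delta+1-c(1-p/q)\leq\delta-1\leq 2. \]
Thus $\delta=3$, $\varepsilon(q)=-1$ and $c(p/q)=1$. Lemma~\ref{steps}(1) forces $p=1$, so $q\in\{3,4,6\}$. By Lemma~\ref{steps}(2), $q$ is the unique largest weight, $2q<d_1<3q$, and all other degrees are less than $q$.

In particular, $\varepsilon$ has no other negative value, and the positive terms in \eqref{total} add up to $6$. We have $\varepsilon(d_1)=1$, and also $\varepsilon(d_1/2)=1$ if $d_1$ is even. This leaves $(q,d_1)=(3,7)$, $(3,8)$ and $(4,9)$, and in each case all remaining values of $\varepsilon$ vanish. The first two are $X_7(1^4,3)$ and $X_8(1^3,2,3)$. In the third, $c(1/3)=1$, while $\varepsilon(3)=0$ gives a weight $3$ besides the weight $4$. So $n(1/3)\geq2$, a contradiction.
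\end{proof}

We can now prove the structure theorem.

\begin{theorem}\label{structure}
Let $X$ be a Calabi--Yau threefold with a toric presentation. Then at least one of the following holds.
\begin{itemize}
\item[(1)] $X$ is genus one fibred.
\item[(2)] $X$ is K3 fibred of degree at most $8$.
\item[(3)] $X$ is birational to $X'=(\Spec R\setminus\{0\})/\widehat G$. Here $R$ is a normal graded complete intersection whose type is in Table~\ref{table}. The group $\widehat G$ acts diagonally on the variables, contains $\C^*$ with finite index, and acts freely outside finitely many orbits. The threefold $X'$ has trivial canonical class and canonical singularities.
\end{itemize}
\end{theorem}

\begin{proof}
Take a minimal presentation. By Lemma~\ref{pairs} we may assume that a circuit $A$ as above exists. If $\delta=1$, we are in case (1) by Proposition~\ref{fibre}.

Let $\delta=2$. Then $G$ is trivial, and the generic fibre is birational to a complete intersection $Y$ with Du Val singularities, $K_Y\sim0$ and $H^1(Y,\cO_Y)=0$. Its minimal resolution is a K3 surface. The five types all have $h^0(\cO_Y(1))\geq3$ and $\cO_Y(1)^2\leq8$. So the moving part $H$ of $|\cO_Y(1)|$ on the resolution is a nonzero nef divisor over $K$ with $H^2\leq8$. If $H^2>0$ we are in case (2). If $H^2=0$ we are in case (1), by Lemma~\ref{fibrations}(2).

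Let $\delta=3$. Then $Z'$ is a point, and $X$ is birational to $Y/G$ with $Y=\Proj R$. Let $\widehat G$ be the kernel of $(\C^*)^A\to\TT_V$. The residue form on $\Spec R$ is $\widehat G$-invariant because $\sum_jd_{ja}=1$. By (F3), it only remains to prove the freeness.

Suppose that a nontrivial element $\gamma=\exp(2\pi i\theta)$, with $\theta\in\Theta$, fixes a subvariety of dimension two in $\Spec R$. Then at least two coordinates of $\theta$ vanish. If $u_\theta=0$, or if $u_\theta=-z$ with $z\in A$, then $\theta$, respectively $\theta+e_z$, is a positive multiple of $w$, and at most one coordinate vanishes. So Lemma~\ref{minimal} gives $c(\theta)\geq2$, and likewise $c(\bar\theta)\geq2$.

The Zariski tangent space of $\Spec R$ at a fixed point is the kernel of the equivariant Jacobian map $\C^A\to\C^I$. By \eqref{symmetry}, $\gamma$ has at least four eigenvalues different from $1$ on it.

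On the other hand, $\Spec R\setminus\{0\}$ is a canonical fourfold, because $Y$ is canonical and $\C^*$ acts freely in codimension one. So it has at worst Du Val singularities in codimension two. At a general point of the fixed subvariety, its tangent space therefore has dimension at most five, and $\gamma$ fixes a plane in that space. This is a contradiction. Only finitely many elements of $\widehat G$ fix a nonzero point, so the proof is complete.
\end{proof}

\section{Counting moduli}\label{sec:count}

We treat the three cases of Theorem~\ref{structure} in reverse order of difficulty. The last two subsections use no toric geometry.

\subsection{Weighted complete intersections}

For a graded complete intersection $R$ with weights $w_a$ and degrees $d_j$, put
\begin{equation}\label{mu}
\mu=\sum_j\dim R_{d_j}-\sum_a\dim R_{w_a}+1.
\end{equation}
The Hilbert series of $R$ is $\prod(1-t^{d_j})/\prod(1-t^{w_a})$, so $\mu$ depends only on the type. Expanding the series gives the values in Table~\ref{table}.

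\begin{proposition}\label{weighted}
In case (3) of Theorem~\ref{structure} we have $h^{2,1}(X)\leq\mu\leq149$.
\end{proposition}

\begin{proof}
By (F2) we may assume that $X$ is a crepant resolution of $X'$. Since $X'$ has rational singularities, deformations of $X$ blow down to deformations of $X'$ \cite[11.4]{KM1}. The members of a fibre of $\Def(X)\to\Def(X')$ are birational to one another. They have only countably many period points, so the fibre is discrete by (F1). Hence $h^{2,1}(X)\leq\dim\Ext^1(\Omega_{X'},\cO_{X'})$.

Consider the stack $\mathcal X=[(\Spec R\setminus\{0\})/\widehat G]$. It agrees with $X'$ outside finitely many points, and both are Cohen--Macaulay of dimension three. Removing these points therefore does not change $\Ext^1(\Omega,\cO)$ for either of them, as in Schlessinger's argument \cite{Schl}. So we may compute on $\mathcal X$, whose tangent complex is
\[ \cO\longrightarrow\bigoplus_a\cO(x_a)\longrightarrow\bigoplus_{j\in I}\cO(g_j) \]
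in degrees $-1,0,1$. These line bundles have no $H^1$ or $H^2$, because $R$ is Cohen--Macaulay of dimension four. So $\Ext^1$ is the $\widehat G$-invariant part of the cokernel of the Jacobian map $\bigoplus R_{w_a}\to\bigoplus R_{d_j}$.

The kernel of that map is the Lie algebra of the group of graded automorphisms of $R$. By (F3), the identity component of this group acts trivially on $\Proj R$, so it is $\C^*$. The cokernel thus has dimension $\mu$.
\end{proof}

\subsection{Genus one fibrations}

\begin{proposition}\label{elliptic}
If $X$ is genus one fibred, then $h^{2,1}(X)\leq491$. If moreover $h^{2,1}(X)>462$, then $h^{1,1}(X)\geq11$.
\end{proposition}

\begin{proof}
By Lemma~\ref{fibrations}(1), we may assume that $X$ and all its small deformations are fibred by a morphism.

\emph{The Jacobian.} Let $X\to B_0$ be the fibration, and let $J\colon y^2=x^3+ax+b$ be the Jacobian of its generic fibre. A multisection gives a dominant rational map $X\dashrightarrow J$ over $B_0$. The holomorphic $3$-form $\omega_X$ is the pullback of a form $\omega_J=\eta\wedge dx/y$, where $\eta$ is a rational $2$-form on $B_0$. Then $\omega_J$ is holomorphic, so $p_g(J)=1$. The tensors
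\[ F_4=a\,\eta^{-4},\qquad F_6=b\,\eta^{-6} \]
are rational sections of $-4K$ and $-6K$ on every model of $B_0$. They do not depend on the scaling of $x$ and $y$.

For a curve $C$ on such a model, put $n_C=\min(\fl{\ord_CF_4/4},\fl{\ord_CF_6/6})$. Pass to the minimal Weierstrass equation at the generic point of $C$. There $\omega_J$ is a generator of the canonical sheaf times the $(-n_C)$-th power of a local equation of $C$. Hence $n_C\leq0$. If $n_C<0$, then $\omega_X$ vanishes along every divisor over $C$. A curve on $B_0$ is dominated by a divisor on $X$, so it has $n_C=0$. Thus $F_4$ and $F_6$ are regular on $B_0$.

Let $\sigma\colon B_1\to B_0$ be the minimal resolution. Then $K_{B_1}+D\equiv\sigma^*K_{B_0}$ with $D\geq0$, so $F_4$ and $F_6$ are regular on $B_1$. They remain regular on a minimal smooth surface $B$ dominated by $B_1$. We have $q(B)=p_g(B)=0$, and $4F_4^3+27F_6^2$ is a nonzero section of $-12K_B$. So $B$ is $\PP^2$, a Hirzebruch surface $\FF_m$, or an Enriques surface.

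\emph{The count.} The threefold $J$ is determined by $(B,F_4,F_6)$. In the Enriques case this triple has at most $12$ parameters. In the other cases, $\Aut(B)\times\C^*$ acts on the pairs $(F_4,F_6)$, where $\lambda\in\C^*$ multiplies them by $\lambda^4$ and $\lambda^6$. The stabiliser is finite, by (F3) applied to $J$. So after moving within the orbit, $J$ is defined over a field of transcendence degree at most
\[ h^0(-4K_B)+h^0(-6K_B)-\dim\Aut(B)-1. \]
For $\PP^2$ this is $272$. On $\FF_m$ we have $\dim\Aut(\FF_m)\geq m+5$ and
\[ h^0(-nK)=\sum_{i=-n}^{n}\max(0,\,2n+1+im). \]
The $i$-th term counts the sections of order $n+i$ along the negative section $E$. If $m\geq13$, this gives $n_E\geq1$, which is impossible.

The expression $h^0(-4K)+h^0(-6K)-m-6$ is convex in $m$. Its values at $m=0,11,12$ are $244$, $462$ and $491$. Applying this to all small deformations of $X$, Lemma~\ref{periods} gives $h^{2,1}\leq491$. It also shows that if $h^{2,1}>462$, then some deformation has $B=\FF_{12}$.

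\emph{The case $B=\FF_{12}$.} We replace $X$ by that deformation. Here $\ord_EF_4\geq4$, and so $\ord_EF_6=5$. Since $(-6K_B-5E)\cdot E=0$, the divisor of $F_6$ equals $5E$ near $E$. Blowing up a point of $E$ would create a pole of $F_6$, so $B_1\to B$ is an isomorphism near $E$.

Over the generic point of $E$, the Jacobian has a fibre of type $II^*$. Multiple fibres occur only for the types $I_n$, so the minimal regular model of the generic fibre of $X$ has the same fibre. Its nine components are not permuted by monodromy, and $\omega_X$ does not vanish along them. They are therefore prime divisors $E_1,\ldots,E_9$ on $X$.

Let $L$ be ample on $B_0$, and let $L'$ be ample on $X$. Suppose that $\sigma$ contracts $E$. Then the $E_i$ lie over a point, and they have a negative definite intersection matrix on a general hyperplane section of $X$. So $L'$, the pullback of $L$, and $E_1,\ldots,E_9$ are numerically independent.

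Suppose that $\sigma$ does not contract $E$. An exceptional curve of $\sigma$ meeting $E$ would occur in the divisor of $F_6$, so there is none. Thus $E$ is a Cartier divisor on $B_0$ with $E^2=-12$. By intersecting with the components of a general fibre over $E$, we see that $L'$, the pullbacks of $L$ and $E$, and $E_1,\ldots,E_8$ are numerically independent. In both cases $h^{1,1}\geq11$.
\end{proof}

\subsection{K3 fibrations}

We need two results from the literature.

\begin{itemize}
\item[(B)] The Borcherds form $\Phi_{12}$ is holomorphic on the affine cone over the period domain of $II_{2,26}=2U\oplus3E_8(-1)$. It is homogeneous of degree $-12$, transforms by the determinant under $O^+(II_{2,26})$, and vanishes, to order one, exactly on the hyperplanes orthogonal to roots \cite{Bor}.

A primitive vector $l\in E_8$ of norm $2d$ embeds $\Lambda=2U\oplus2E_8(-1)\oplus\langle-2d\rangle$ in $II_{2,26}$. The \emph{quasi-pullback} of $\Phi_{12}$ to $\Lambda$ is obtained by dividing by the linear forms of the positive roots orthogonal to $\Lambda$, and then restricting. It is a cusp form if there is at least one such root \cite[Thm.~6.2]{GHS}.

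\item[(N)] Let $\pi\colon X\to\PP^1$ be a K3 fibration on a Calabi--Yau threefold, and let $\omega_s$ generate $\pi_*K_{X/\PP^1}$ near a point $p=\{s=0\}$. Then $\|\omega_s\|^2=(\omega_s,\overline{\omega_s})$ is comparable to $|s|^{2(\alpha-1)}\bigl|\log|s|\bigr|^{\beta}$. Here $\alpha\leq1$ is the log canonical threshold of the fibre $X_p$. The number $\beta+1$ is the largest number of divisors computing $\alpha$ that have a common point on a log resolution \cite[Thm.~A]{EFM}.
\end{itemize}

\begin{proposition}\label{K3}
Let $X$ be K3 fibred of degree at most $8$. Then $h^{2,1}(X)\leq479$, or a deformation of a minimal model of $X$ is genus one fibred.
\end{proposition}

\begin{proof}
By Lemma~\ref{fibrations}(2) we may assume that the fibration is a morphism $\pi\colon X\to\PP^1$. The sheaf $R^1\pi_*\cO_X=R^1\pi_*K_X$ is torsion free by Koll\'ar's theorem, hence zero. So $H^1(X,\pi^*\cO(1))=0$, and $\pi$ extends to small deformations. So does the class $H$. We replace $X$ by a very general deformation, and assume that it is not genus one fibred.

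Let $\Pi$ be the Picard lattice of a very general fibre, and let $T=\Pi^\perp$ be its transcendental lattice. After dividing $H$ by an integer, it is a primitive monodromy invariant class with $H^2=2d$ and $1\leq d\leq4$. Its orthogonal complement is $\Lambda$, which we embed as in (B). The roots of $l^\perp\subset E_8$ form a system of type
\[ E_7,\quad D_7,\quad E_6+A_1,\quad A_7\qquad\text{for }d=1,2,3,4. \]
Monodromy acts trivially on the discriminant group of $\Lambda$. So it extends to $II_{2,26}$, acting trivially on $l^\perp$.

Let $\cR$ be the system of all roots of $II_{2,26}$ orthogonal to $T$, and put $k=12+|\cR|/2$. Let $\Sigma\subset\PP^1$ be the set of points with nontrivial local monodromy on $T$.

\medskip\noindent\emph{Step 1: $|\Sigma|\leq4k$.} Let $\Psi$ be the quasi-pullback of $\Phi_{12}$ to $T$. It is homogeneous of degree $-k$, and monodromy changes it at most by a sign. It vanishes at $\omega$ exactly when $\omega$ is orthogonal to a root outside $\cR$. In particular, it does not vanish at the period of a very general fibre.

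We claim that $|\Psi(\omega)|\leq C\|\omega\|^{-k}$. The analogous bound holds for the quasi-pullback $\Psi_\Lambda$ to $\Lambda$, of weight $k_0$ say, because it is a cusp form. Fix a general vector $v\in\Lambda\otimes\R$ orthogonal to $T$. For $|\zeta|$ at most a small constant times $\|\omega\|$, the vector
\[ \omega_\zeta=\omega+\zeta v-\frac{\zeta^2(v,v)}{2\|\omega\|^2}\,\overline\omega \]
is a period point with norm comparable to $\|\omega\|$. Up to a fixed nonzero constant, $\Psi(\omega)$ is the coefficient of $\zeta^{k-k_0}$ in $\Psi_\Lambda(\omega_\zeta)$. So Cauchy's estimate proves the claim.

By (N), $\|\omega_s\|$ is bounded below near every point of $\PP^1$. Hence $\psi=\Psi(\omega_s)^2\,\omega_s^{\otimes2k}$ extends to a nonzero holomorphic section of
\[ (\pi_*K_{X/\PP^1})^{\otimes2k}=\cO(4k). \]
It suffices to show that $\psi$ vanishes at each $p\in\Sigma$. If $\|\omega_s\|\to\infty$ at $p$, this follows from the claim.

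Otherwise $\alpha=1$ and $\beta=0$ in (N). So $(X,X_p)$ is log canonical, and no two of its log canonical places meet on a log resolution. Their union is connected \cite[Thm.~5.48]{KM2}, so there is only one. Thus $(X,X_p)$ is purely log terminal, and $X_p$ is a K3 surface with Du Val singularities.

By simultaneous resolution after a base change, $\omega_s$ tends to a period point $\omega_0$ that is orthogonal to all vanishing cycles. These cycles are roots of $\Lambda$, and the local monodromy is a product of reflections in them. Since $p\in\Sigma$, one of them is not orthogonal to $T$. Hence $\Psi(\omega_0)=0$.

\medskip\noindent\emph{Step 2: the number of moduli.} Since $X$ is very general, the fibrations $X_t\to\PP^1$ are topologically trivial for small $t$, the lattice $\Pi$ stays algebraic, and the points of $\Sigma$ move holomorphically. Adding points if necessary, assume that $|\Sigma|\geq3$, and keep three of the points fixed.

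Map $t$ to the positions of the other points together with the period of the fibre over a fixed base point. The target has dimension $|\Sigma|-3+\rk T-2$. Along a connected fibre of this map, the variation of Hodge structure on $T$ over $\PP^1\setminus\Sigma$ is constant, by the rigidity theorem \cite[7.24]{Schm}. So the Hodge structure on $H^1(\PP^1,j_*T_\Q)$ is constant too, where $j$ is the inclusion of $\PP^1\setminus\Sigma$. This is a summand of $H^3(X_t,\Q)$ whose complexification contains $H^{3,0}$ \cite{Zu}. By (F1), the fibres of the map are discrete.

Since $\rk T\leq28-\rk\cR$, Step 1 gives
\[ h^{2,1}(X)\leq4k-5+\rk T\leq71+e(\cR),\qquad\text{where }e(\cR)=2|\cR|-\rk\cR. \]
The function $e$ is additive, and takes the following values:
\[
\begin{array}{ccccccccccccc}
A_1&A_2&A_3&A_4&A_5&A_6&A_7&A_8&D_4&D_5&D_7&D_8&E_6\\ \hline
3&10&21&36&55&78&105&136&44&75&161&216&138
\end{array}
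\]
and $e(E_7)=245$.

\medskip\noindent\emph{Step 3: $e(\cR)\leq408$.} Monodromy acts on the orthogonal complement of $T$ in $II_{2,26}$ through a finite group $\Gamma$. Let $W$ be the space of rational invariants there, with the sign of the form reversed. Let $L=\Pi_\Q^\Gamma$, and let $I_n$ denote the sum of $n$ squares over $\Q$.

We have $E_8\otimes\Q\cong I_8$, and hence $L(-1)\oplus I_8\cong U\oplus W$. By Lemma~\ref{fibrations}(2), $L$ is anisotropic. Meyer's theorem and Witt cancellation now give
\begin{equation}\label{anisotropic}
\dim W\leq10,\qquad W\text{ has no subspace isometric to }I_8.
\end{equation}

The group $\Gamma$ fixes $l^\perp$ pointwise and fixes an ample class in $\Pi$. A root of $\cR$ orthogonal to $l^\perp$ lies in $\Pi$, so it is not orthogonal to the ample class. Hence $\Gamma$ fixes a Weyl chamber of $\cR$, and acts by diagram automorphisms. By \eqref{anisotropic} it has at most ten orbits on the simple roots.

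Let $\cR_0$ be the component of $\cR$ that contains the fixed subsystem $E_7$, $D_7$, $E_6$ or $A_7$. If $\cR_0=A_n$, then $\Gamma$ acts trivially on it, since it fixes an $A_2$. The invariants of $D_n$ contain $I_{n-1}$, and both $A_8$ and $E_8$ are rationally isometric to $I_8$. So \eqref{anisotropic} leaves
\[ \cR_0\in\{E_6,\ A_7,\ D_7,\ D_8,\ E_7\}. \]
Write $\cR=\cR_0+\cR'$. A $\Gamma$-orbit of components of $\cR'$ accounts for at least two orbits of simple roots if its type is $A_3$, $A_4$ or $D_4$. It accounts for at least three for $A_5$ and $A_6$, at least four for $A_7$, $A_8$, $D_5$ and $E_6$, and at least five for larger types. A sum of systems $A_1,\ldots,A_6,D_4$ has $e\leq13\cdot\mathrm{rank}$.

If $\cR_0=E_6$, then $\cR'$ has rank at most $20$, has at most four orbits of simple roots, and contains a fixed root. If $A_7$, $A_8$, $D_5$ or $E_6$ occurs in $\cR'$, it is therefore all of $\cR'$. In any case $e(\cR')\leq260$, and $e(\cR)\leq398$.

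In the other cases, $\cR'$ has rank at most $19$ and at most three orbits of simple roots. If $\cR_0$ is $A_7$ or $D_7$, then $e(\cR)\leq161+13\cdot19=408$.

Let $\cR_0$ be $E_7$ or $D_8$. Its invariants contain $E_7\otimes\Q$ or $I_7$ respectively, and $(E_7\otimes\Q)\oplus\langle2\rangle\cong I_8$. So the invariants of $\cR'$ do not represent $2$ in the first case, and do not represent $1$ in the second. There are three possibilities.
\begin{itemize}
\item $\cR'$ contains $A_5$ or $A_6$. Then it is a single orbit of $m\leq3$ components. Each component has three orthogonal roots fixed by its diagram automorphism. For $m=3$ their orbit sums span $\langle6,6,6\rangle$, which represents both $1$ and $2$. So $m\leq2$ and $e(\cR')\leq156$.
\item $\cR'$ contains $D_4$. Then it is an orbit $mD_4$ together with at most one orbit of components $A_1$ or $A_2$. If $m\leq3$, then $e(\cR')\leq132+30=162$. If $m=4$, then $e(\cR')\leq176+10=186$. In that case the sum of the four highest roots is invariant of norm $8$, so $\cR_0=D_8$.
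\item Otherwise all components are among $A_1,\ldots,A_4$. With $m\leq 4$ components $A_4$, no $A_3$ occurs unless $m=0$. Hence $e(\cR')\leq4\cdot36+5\cdot3=159$.
\end{itemize}
Thus $e(\cR)\leq\max(245+162,\,216+186)=407$.

Steps 2 and 3 together give $h^{2,1}(X)\leq479$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
The threefold $X$ has a toric presentation, so Theorem~\ref{structure} applies. Hodge numbers are unchanged by deformation and by passing to a minimal model. Propositions~\ref{weighted}, \ref{elliptic} and \ref{K3} therefore show that either $h^{2,1}\leq479$, or $h^{2,1}\leq491$ and $h^{1,1}\geq11$. In both cases $h^{2,1}\leq491$ and $h^{2,1}-h^{1,1}\leq480$. If $X$ has no fibration of either kind, it is in case (3) of Theorem~\ref{structure}, and $h^{2,1}\leq149$.
\end{proof}

\section{Nef-partitions and their Gorenstein polytopes}\label{sec:nef}

A \emph{nef-partition} is a Minkowski decomposition $\Delta=\Delta_1+\cdots+\Delta_r$ of a reflexive polytope into lattice polytopes that contain $0$. It is \emph{irreducible} if no partial sum $\Delta_J=\sum_{j\in J}\Delta_j$, with $J$ nonempty and proper, has $0$ in its relative interior. Reducible nef-partitions split as direct sums of irreducible ones \cite[Thm.~5.8]{BB1}.

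Let $\dim\Delta=r+3$, and let $f_j$ be a general Laurent polynomial with Newton polytope $\Delta_j$. The closure of $V(f_1,\ldots,f_r)$ in a maximal projective crepant partial resolution of the toric variety of $\Delta$ is a smooth threefold $X$ with trivial canonical class \cite{BB1}. This is the threefold of Theorem~\ref{main}.

\begin{proof}[Proof of Theorem~\ref{main}]
We first check that no proper partial sum $\Delta_J$ has a lattice point $m$ in its relative interior. By irreducibility, such a point is nonzero, so it lies on a facet of $\Delta$. The inner normal of this facet takes its minimum $-1$ on $\Delta_J\subset\Delta$ at $m$. It is therefore constant on $\Delta_J$, which contradicts $0\in\Delta_J$.

By \cite[Cor.~3.5]{BB1}, $X$ is then connected with $H^1(X,\cO_X)=0$. So it is a Calabi--Yau threefold, and Theorem~\ref{general} gives $h^{2,1}(X)\leq491$ and $\chi(X)\geq-960$.

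By \cite[Thm.~5.8]{NS}, a nef-partition is irreducible if and only if its Cayley polytope is an irreducible Gorenstein polytope. The latter notion is invariant under duality of Gorenstein polytopes. So the dual nef-partition is irreducible too, and the same bounds hold for its threefold $X^\times$. By \cite[Thm.~4.15]{BB2}, we have $h^{1,1}(X)=h^{2,1}(X^\times)$ and $\chi(X)=-\chi(X^\times)$. This proves \eqref{KS}.
\end{proof}

In combinatorial terms, let $P$ be an irreducible Gorenstein polytope of Calabi--Yau dimension three that is the Cayley polytope of a nef-partition. Then, whatever its dimension and index,
\[ E_{st}(P;u,v)=(1-u^3)(1-v^3)+a\,(uv+u^2v^2)-b\,(u^2v+uv^2) \]
with $1\leq a,b\leq491$ and $|a-b|\leq480$.

\section{Further questions}\label{sec:questions}

Our proof uses an actual threefold on each side of the mirror. It does not cover Gorenstein polytopes that do not come from nef-partitions.

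\begin{question}
Does \eqref{KS} hold for every Gorenstein polytope $P$ of Calabi--Yau dimension three with $E_{st}(P;u,0)=1-u^3$?
\end{question}

The hypersurfaces of \cite{KS} also satisfy $h^{1,1}+h^{2,1}\leq502$. We bound the two Hodge numbers on opposite sides of the mirror, so our method does not give this inequality.

\begin{question}
Does $h^{1,1}+h^{2,1}\leq502$ hold for all threefolds defined by irreducible nef-partitions?
\end{question}

Finally, the bound in Proposition~\ref{K3} suffices for our purpose but is probably far from optimal. The computations of \cite{HT} suggest the following.

\begin{question}
Is every Calabi--Yau threefold with a toric presentation and $h^{2,1}\geq150$ genus one fibred?
\end{question}

\begin{thebibliography}{KKRS}
\footnotesize

\bibitem[Ba]{Ba} V.~Batyrev, \emph{Dual polyhedra and mirror symmetry for Calabi--Yau hypersurfaces in toric varieties}, J. Algebraic Geom. \textbf{3} (1994), 493--535.

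\bibitem[BB1]{BB1} V.~Batyrev and L.~Borisov, \emph{On Calabi--Yau complete intersections in toric varieties}, in: Higher-dimensional complex varieties (Trento, 1994), de Gruyter (1996), 39--65.

\bibitem[BB2]{BB2} V.~Batyrev and L.~Borisov, \emph{Mirror duality and string-theoretic Hodge numbers}, Invent. Math. \textbf{126} (1996), 183--203.

\bibitem[BN]{BN} V.~Batyrev and B.~Nill, \emph{Combinatorial aspects of mirror symmetry}, Contemp. Math. \textbf{452} (2008), 35--66.

\bibitem[Bor]{Bor} R.~Borcherds, \emph{Automorphic forms on $O_{s+2,2}(\R)$ and infinite products}, Invent. Math. \textbf{120} (1995), 161--213.

\bibitem[BKPS]{BKPS} R.~Borcherds, L.~Katzarkov, T.~Pantev and N.~Shepherd-Barron, \emph{Families of K3 surfaces}, J. Algebraic Geom. \textbf{7} (1998), 183--193.

\bibitem[Bo]{Bo} L.~Borisov, \emph{Towards the mirror symmetry for Calabi--Yau complete intersections in Gorenstein toric Fano varieties}, arXiv:alg-geom/9310001.

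\bibitem[BL]{BL} L.~Borisov and Z.~Li, \emph{On complete intersections with trivial canonical class}, arXiv:1404.7490.

\bibitem[BDPP]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

\bibitem[CDLS]{CDLS} P.~Candelas, A.~Dale, C.~L\"utken and R.~Schimmrigk, \emph{Complete intersection Calabi--Yau manifolds}, Nuclear Phys. B \textbf{298} (1988), 493--525.

\bibitem[DM]{DM} C.~Doran and J.~Morgan, \emph{Mirror symmetry and integral variations of Hodge structure underlying one-parameter families of Calabi--Yau threefolds}, in: Mirror symmetry V, AMS/IP Stud. Adv. Math. \textbf{38} (2006), 517--537.

\bibitem[EFM]{EFM} D.~Eriksson, G.~Freixas i Montplet and C.~Mourougane, \emph{Singularities of metrics on Hodge bundles and their topological invariants}, arXiv:1611.03017.

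\bibitem[Gh]{Gh} M.~Ghirlanda, \emph{Calabi--Yau complete intersections in fake weighted projective spaces}, arXiv:2602.13057.

\bibitem[Gra]{Gra} A.~Grassi, \emph{On minimal models of elliptic threefolds}, Math. Ann. \textbf{290} (1991), 287--301.

\bibitem[GHS]{GHS} V.~Gritsenko, K.~Hulek and G.~K.~Sankaran, \emph{The Kodaira dimension of the moduli of K3 surfaces}, Invent. Math. \textbf{169} (2007), 519--567.

\bibitem[Gro]{Gro} M.~Gross, \emph{A finiteness theorem for elliptic Calabi--Yau threefolds}, Duke Math. J. \textbf{74} (1994), 271--299.

\bibitem[SGA]{SGA} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland (1968).

\bibitem[HT]{HT} Y.-C.~Huang and W.~Taylor, \emph{On the prevalence of elliptic and genus one fibrations among toric hypersurface Calabi--Yau threefolds}, arXiv:1809.05160.

\bibitem[KMM]{KMM} S.~Keel, K.~Matsuki and J.~McKernan, \emph{Log abundance theorem for threefolds}, Duke Math. J. \textbf{75} (1994), 99--119; corrections, ibid. \textbf{122} (2004), 625--630.

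\bibitem[KVX]{KVX} H.-C.~Kim, C.~Vafa and K.~Xu, \emph{Finite landscape of 6d $N=(1,0)$ supergravities}, arXiv:2411.19155.

\bibitem[KKRS]{KKRS} A.~Klemm, M.~Kreuzer, E.~Riegler and E.~Scheidegger, \emph{Topological string amplitudes, complete intersection Calabi--Yau spaces and threshold corrections}, arXiv:hep-th/0410018.

\bibitem[KN]{KN} J.~Knupfer and B.~Nill, \emph{Decomposing Gorenstein polytopes of large index}, arXiv:2609.18873.

\bibitem[Ko1]{Ko1} J.~Koll\'ar, \emph{Flops}, Nagoya Math. J. \textbf{113} (1989), 15--36.

\bibitem[Ko2]{Ko2} J.~Koll\'ar, \emph{Deformations of elliptic Calabi--Yau manifolds}, arXiv:1206.5721.

\bibitem[KM1]{KM1} J.~Koll\'ar and S.~Mori, \emph{Classification of three-dimensional flips}, J. Amer. Math. Soc. \textbf{5} (1992), 533--703.

\bibitem[KM2]{KM2} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press (1998).

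\bibitem[KS]{KS} M.~Kreuzer and H.~Skarke, \emph{Complete classification of reflexive polyhedra in four dimensions}, arXiv:hep-th/0002240.

\bibitem[MM]{MM} Y.~Miyaoka and S.~Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. \textbf{124} (1986), 65--69.

\bibitem[NS]{NS} B.~Nill and J.~Schepers, \emph{Gorenstein polytopes and their stringy $E$-functions}, arXiv:1005.5158.

\bibitem[Schl]{Schl} M.~Schlessinger, \emph{Rigidity of quotient singularities}, Invent. Math. \textbf{14} (1971), 17--26.

\bibitem[Schm]{Schm} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973), 211--319.

\bibitem[Ta]{Ta} W.~Taylor, \emph{On the Hodge structure of elliptically fibered Calabi--Yau threefolds}, arXiv:1205.0952.

\bibitem[Xu]{Xu} K.~Xu, \emph{Picard ranks and Hodge numbers of Calabi--Yau varieties}, arXiv:2611.30618.

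\bibitem[Zu]{Zu} S.~Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. \textbf{109} (1979), 415--476.

\end{thebibliography}
\end{document}
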